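\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\hw}{\widehat w}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\tolaw}{\overset{\mathrm{law}}{\underset{n\to\infty}{\longrightarrow}}}

\title[Airy law at polylogarithmic degree]{Airy law at the spectral edge of sparse Wigner matrices with polylogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

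\begin{document}

\begin{abstract}
Let $\Xi_n$ be an $n\times n$ sparse Wigner matrix with symmetrically distributed entries and on average $p_n$ nonzero entries in each row. Edge universality is known when $p_n\ge n^\epsilon$, with a random centering given by a finite expansion in $1/p_n$. We prove it down to $p_n$ of order $(\log n)^6$, and we identify the centering: it is the spectral radius $\rho_n$ of the universal covering tree of the weighted graph $|\Xi_n|$. We show that (1) the extreme eigenvalues, centered at $\pm\rho_n$ and scaled by $n^{2/3}$, converge to two independent GOE Airy processes, even when all absolute values of the entries are frozen; (2) $\|\Xi_n\|\le\rho_n$ with probability tending to $0.69\ldots$; and (3) with a deterministic centering, the top eigenvalue is Gaussian on the scale $(np_n)^{-1/2}$. The entries may be unbounded, provided they stay a factor $(\log n)^3$ below the size that creates outliers. The proof also shows that for each $d\ge3$ and almost every $d$-regular graph, about $69\%$ of the signings satisfy the Ramanujan bound. We use a moment method in the signs alone, with weights given by the Green function of the covering tree.
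\end{abstract}

\maketitle

\section{Introduction}

Consider a real symmetric $n\times n$ matrix whose entries above the diagonal are independent copies of $a/\sqrt n$, where $a$ has mean zero and unit variance. If $a$ has a finite fourth moment, the largest eigenvalue tends to $2$ \cite{BY}. On the scale $n^{-2/3}$, the top eigenvalues then converge to the GOE Airy process $\chi_1>\chi_2>\cdots$, whose first point has the Tracy--Widom distribution function $F_1$ \cite{Sos,LY}. Heavier tails produce outliers \cite{ABP}. At the crossover, Diaconu \cite{Dia} found a deformed Fr\'echet law, and Han \cite{Han} extended it to sparse matrices and weighted regular graphs.

For sparse matrices with $p_n$ nonzero entries per row, the edge fluctuations in the absence of outliers are the subject of a long series of works. The Tracy--Widom law holds for $p_n\gg n^{2/3}$ \cite{EKYY}, and after a deterministic shift for $p_n\gg n^{1/3}$ \cite{LS}. Below $n^{1/3}$ the edge itself has larger, Gaussian fluctuations \cite{HLY,HK}. Huang and Yau \cite{HY}, following the higher order expansion of \cite{Lee}, proved that the Airy process reappears around a random edge for every $p_n\ge n^\epsilon$.

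These works locate the edge by an expansion of fixed order in $1/p_n$. When $p_n=n^{o(1)}$, every power of $1/p_n$ is far above $n^{-2/3}$. In that regime the extreme eigenvalues are known to leading order \cite{BBK,TY,ADK1,Han}, and Poisson statistics are known for the outliers of Erd\H os--R\'enyi graphs with $p_n=O(\log n)$ \cite{ADK2}. To our knowledge, the fluctuations at an edge without outliers have remained open. In this paper we determine them. The expansion is replaced by an exact object, the universal cover of the matrix.

\subsection{Sparse Wigner matrices}

\begin{Definition}[Sparse Wigner matrix]
Let $a$ be a real random variable with symmetric law and $\E a^2=1$. For $i<j$ take independent variables $a_{ij}\sim a$ and $b_{ij}\sim\operatorname{Ber}(p_n/n)$. Let $\Xi_n$ be the symmetric matrix with zero diagonal and
$$(\Xi_n)_{ij}=b_{ij}a_{ij}/\sqrt{p_n},\qquad i<j.$$
\end{Definition}

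\begin{Definition}[Universal cover]
Let $M$ be a symmetric $n\times n$ matrix with zero diagonal, and let $\mathbb T$ be the universal covering tree of the complete graph $K_n$. Give each edge of $\mathbb T$ above $\{i,j\}$ the weight $|M_{ij}|$. We write $\rho(M)$ for the norm of the resulting weighted adjacency operator on $\ell^2(\mathbb T)$.
\end{Definition}

Eigenvalues are listed in decreasing order, and $(\chi_i')$ is an independent copy of $(\chi_i)$. We say that a convergence in law holds \emph{conditionally} on some data if, for every bounded continuous test function, the conditional expectation converges in probability.

\begin{theorem}\label{main}
Assume that $(\log n)^6\le p_n\le n^{1/50}$ and
\begin{equation}\label{tail}
np_n\,\Pp\big(|a|>\sqrt{p_n}\,(\log n)^{-3}\big)\to0.
\end{equation}
Put $\rho_n=\rho(\Xi_n)$ and $\lambda_i=\lambda_i(\Xi_n)$. Then the following hold.
\begin{enumerate}
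\item (Joint distribution) For every $k$, conditionally on the absolute values of all entries, and hence also unconditionally,
$$n^{2/3}\big(\lambda_i-\rho_n,\ -\lambda_{n+1-i}-\rho_n\big)_{i\le k}\tolaw(\chi_i,\chi_i')_{i\le k}.$$
\item (Ramanujan bound) $\Pp(\|\Xi_n\|\le\rho_n)\to F_1(0)^2=0.69\ldots$.
\item (Top eigenvalue) We have $\E a^4<\infty$, and there are deterministic $m_n\to2$ such that
$$\sqrt{np_n}\,(\lambda_1-m_n)\tolaw\mathcal N(0,2\E a^4).$$
\end{enumerate}
\end{theorem}

Part (1) implies that the gaps $n^{2/3}(\lambda_i-\lambda_{i+1})$ have the GOE limit, a statement which involves no centering. Part (3) shows that the centering in (1) has to be random.

\begin{remark}
For bounded $a$, condition \eqref{tail} holds once $p_n\ge C(\log n)^6$. For $\Pp(|a|>x)\le Ce^{-x^b}$ it holds when $p_n\ge(\log n)^\gamma$ with $\gamma>6+2/b$. It says that no $|b_{ij}a_{ij}|$ exceeds $\sqrt{p_n}(\log n)^{-3}$, while the outliers of \cite{Han} are caused by values above $\sqrt{p_n}$.

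A lower bound on $p_n$ of order $\log n$ is needed to exclude outliers \cite{TY,ADK1}. We do not treat the range between $\log n$ and $(\log n)^6$. The symmetry of $a$ is essential to our proof, so unsigned Erd\H os--R\'enyi graphs are not covered. The upper bound on $p_n$ has not been optimized, since polynomial degrees are treated in \cite{HY}.
\end{remark}

\subsection{Weighted regular graphs}

\begin{Definition}[Signed regular graph]
Fix $d\ge3$, and let $G_n$ be a uniformly random simple $d$-regular graph on $n$ vertices, with $nd$ even. Let $\mathcal M_n$ be its adjacency matrix, with each edge multiplied by an independent uniform sign.
\end{Definition}

\begin{theorem}\label{regular}
Put $n_*=nd(d-1)/(d-2)^2$ and $\lambda_i=\lambda_i(\mathcal M_n)/\sqrt{d-1}$. For every $k$, conditionally on $G_n$,
$$n_*^{2/3}\big(\lambda_i-2,\ -\lambda_{n+1-i}-2\big)_{i\le k}\tolaw(\chi_i,\chi_i')_{i\le k}.$$
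In particular, for all but a fraction $o(1)$ of the $d$-regular graphs on $n$ vertices, the proportion of signings of norm at most $2\sqrt{d-1}$ is $F_1(0)^2+o(1)$.
\end{theorem}

\begin{remark}
Sodin \cite{Sod} studied the Tracy--Widom limit for this model, with the graph and the signs averaged together. The point of Theorem \ref{regular} is that the graph is frozen. For a frozen graph, the Tracy--Widom law was known for degrees above $n^{2/3}$ \cite{LZ}, and for fixed degree the norm was known up to $o(1)$ \cite{MOP}. The unsigned random regular graph is treated in \cite{HMY}.

Bilu and Linial \cite{BL} conjectured that every $d$-regular graph has a signing of norm at most $2\sqrt{d-1}$. This is true for bipartite graphs \cite{MSS}, and counterexamples in every degree appear in \cite{Bei}. By Theorem \ref{regular} it is true for almost all graphs.
\end{remark}

\subsection{Plan of the paper}
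In Section \ref{sec2} we prove Theorem \ref{main} through a general criterion, Proposition \ref{criterion}. In Section \ref{sec3} we check the criterion for regular graphs.

Traces of powers of order $n^{2/3}$ and their expansion in cubic diagrams come from Soshnikov \cite{Sos} and Feldheim--Sodin \cite{FS}. The link between Green functions on the cover and non-backtracking walks is classical, see \cite{AFH,Ana}. We add two ingredients. First, the Green function at $\rho_n$ makes the non-backtracking walk exactly critical, which sums all corrections in $1/p_n$ at once. Second, we average over the signs only, and show that a typical graph has no subgraph that can trap a walk of length $O(n^{2/3})$.

\section{Proof for sparse Wigner matrices}\label{sec2}

Throughout, $X=(\varepsilon_{xy}w_{xy})$ is symmetric with zero diagonal. The weights $w_{xy}\ge0$ may be random, and the $\varepsilon_{xy}$, $x<y$, are independent uniform signs, independent of $w$. Let $A$ be the weighted adjacency operator on $\mathbb T$, and $\rho=\|A\|$. We abbreviate non-backtracking as NB. Once a lift of $x$ is fixed, the vertices of $\mathbb T$ are the NB walks from $x$.

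\subsection{Preliminary computations}

Let $\lambda>\rho$. Write $G_x(\lambda)$ for the diagonal entry of $(\lambda-A)^{-1}$ at a lift of $x$. For $x\ne y$, cut an edge of $\mathbb T$ above $\{x,y\}$, and let $g_{xy}(\lambda)$ be the diagonal resolvent entry at its endpoint above $y$. These functions are positive and decreasing. Schur's complement formula gives
\begin{equation}\label{cavity}
\frac1{g_{xy}}=\lambda-\sum_{z\ne x}w_{yz}^2g_{yz},\qquad \frac1{G_x}=\lambda-\sum_yw_{xy}^2g_{xy}.
\end{equation}
It follows that $G_xg_{xy}=G_yg_{yx}$. Put $\hw_{xy}(\lambda)=w_{xy}\sqrt{g_{xy}g_{yx}}$. For an NB walk $\gamma=(x_0,\dots,x_\ell)$ we have
\begin{equation}\label{green}
(\lambda-A)^{-1}(x_0,\gamma)=G_{x_0}\prod_{i=1}^\ell w_{x_{i-1}x_i}g_{x_{i-1}x_i}=\sqrt{G_{x_0}G_{x_\ell}}\prod_{i=1}^\ell\hw_{x_{i-1}x_i}(\lambda).
\end{equation}

Values at $\lambda=\rho$ are limits from the right. We write $\hw=\hw(\rho)$ and $\beta=\max\hw_{xy}$. The \emph{mass} of a walk, or of a map from a graph to $K_n$, is the product of $\hw^2$ over its edges. For a subgraph $H$ of $K_n$, let $R_H(x,y)$ be the sum, over all NB walks in $H$ from $x$ to $y$, of the product of $\hw$ along the walk. The trivial walk is included.

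\begin{Definition}[Admissible weights]\label{adm}
Let $\vartheta\in(0,1]$ be a constant, $n'\asymp n$ deterministic, $n_*=n'/\vartheta^2$ and $L=\lceil C_0\log n\rceil$. The weights are \emph{admissible} if there are events $\Omega_n$, determined by $w$, with $\Pp(\Omega_n)\to1$, such that \textup{(A1)--(A3)} hold uniformly on $\Omega_n$ and \textup{(A4)} holds.
\begin{enumerate}
\item[(A1)] (Square root edge) We have $\rho=2+o(1)$, and for $0<\kappa\le n^{-1/15}$,
\begin{gather*}
\hw_{xy}(\rho+\kappa)=\hw_{xy}\,e^{-(1+o(1))\sqrt\kappa},\qquad G_x(\rho+\kappa)=\vartheta^{-1}+o(1),\\
\sum_x\big(G_x(\rho)-G_x(\rho+\kappa)\big)=(1+o(1))\,n_*\sqrt\kappa .
\end{gather*}
\item[(A2)] (Mixing) The NB walks of any given length from any given vertex have total mass at most $C$. For $\ell>L$, those of length $\ell$ with first step $e$ and last step $f$ have total mass $(1+o(1))\hw_e^2\hw_f^2/n'$. Also $\beta^L\le n^{-2}$, and
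$$\sum_{x,y}\hw_{xy}^2=(1+o(1))n',\qquad\sum_x\ \sum_{y_1,y_2,y_3\ \mathrm{distinct}}\ \prod_{i=1}^3\hw_{xy_i}^2=(1+o(1))\vartheta n'.$$
\item[(A3)] (No traps) If $H$ has at most $n^{0.7}$ vertices and at most $n^{0.7}$ edges, then $\|R_H\|\le\Lambda:=(\log n)^5$.
\item[(A4)] (Subgraph counts) Let $\Gamma$ be a simple graph with $v$ vertices and $t\le n^{0.7}$ edges. Suppose its edge set is a union of $s$ paths or cycles of length at most $L$. If $M_\Gamma$ is the total mass of the injective maps $\Gamma\to K_n$, then $\E[1_{\Omega_n}M_\Gamma]\le C^{s+1}n^{v-t}$.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{criterion}
For admissible weights and every $k$, conditionally on $w$,
$$n_*^{2/3}\big(\lambda_i(X)-\rho,\ -\lambda_{n+1-i}(X)-\rho\big)_{i\le k}\tolaw(\chi_i,\chi_i')_{i\le k}.$$
\end{Proposition}

We first check admissibility, and then prove the proposition in Sections \ref{secexp}--\ref{secend}.

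\subsection{The Green function at the edge}

Here $L=\lceil\log n\rceil$ and $\delta=C_1(\log n)^{-5/2}$ for a constant $C_1$, so that $L^2\delta\to0$. With $S=(w_{xy}^2)$, consider the conditions
\begin{equation}\label{good}
\max_{x,y} w_{xy}\le2(\log n)^{-3},\qquad\|S-n^{-1}\mathbf 1\mathbf 1^T\|\le\delta,\qquad\max_x\Big|\sum_yS_{xy}-1\Big|\le\delta .
\end{equation}

\begin{lemma}\label{edge}
Under \eqref{good}, \textup{(A1)} and \textup{(A2)} hold with $\vartheta=1$ and $n'=n$, and $g_{xy}(\rho)=1+O(L\delta)$. If $\tilde w$ also satisfies \eqref{good} and differs from $w$ only at the pair $\{x,y\}$, then
\begin{equation}\label{deriv}
\rho(\tilde w)-\rho(w)=(2+o(1))\,(\tilde w_{xy}^2-w_{xy}^2)/n .
\end{equation}
\end{lemma}

\begin{proof}
On functions of ordered pairs define $(\cS f)(x,y)=\sum_{z\ne x}w_{yz}^2f(y,z)$. Then \eqref{cavity} reads $1/g=\lambda-\cS g$, and $\cS1=1+O(\delta)$. Put $\pi(x,y)=w_{xy}^2/n$, a measure of total weight $1+O(\delta)$.

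\emph{Step 1: mixing.} Dividing the rows of $S$ by their sums gives a reversible Markov kernel. Its stationary law is $(1+O(\delta))/n$ and its other eigenvalues are $O(\delta)$. Hence all entries of $S^j$ are $(1+O(L\delta))/n$ for $L-3\le j\le L$.

Without the NB constraint, $\cS^L((x,y),(x',y'))$ would equal $S^{L-1}(y,x')w_{x'y'}^2$. The walks that backtrack at a given time contribute $O(\max w^2)\,w_{x'y'}^2/n$. Therefore
\begin{equation}\label{mix}
\cS^L(e,f)=(1+O(L\delta))\,\pi(f).
\end{equation}

\emph{Step 2: $g$ is almost constant.} Fix $\lambda>\rho$, and let $g_0=\min g$ and $\omega=\max g-g_0$. Differentiating \eqref{cavity} shows that the positive function $\psi=-g'/g^2$ satisfies
\begin{equation}\label{sub}
\psi=1+\cS(g^2\psi).
\end{equation}
At a minimum of $\psi$ this gives $g_0\le1+O(\delta)$.

Suppose $\omega\le1$, and put $\xi=g-g_0$. Subtract the equations \eqref{cavity} at a general pair and at a pair where $g=g_0$. This gives $\xi/(gg_0)=\cS\xi-c+O(\delta)$, with a constant $c=O(\omega)$. Hence
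$$\xi=g_0^2\cS\xi-g_0^2c+O(\delta+\omega^2).$$
Iterate $L$ times, using \eqref{mix} and $\cS^i1=1+O(L\delta)$ for $i\le L$. We find that $\xi$ is constant up to $O(L\delta+L\omega^2+L^2\delta\,\omega)$. Thus $\omega\le C(L\delta+L\omega^2)$, which excludes $2CL\delta<\omega<1/(2CL)$. Since $\omega$ is continuous and vanishes as $\lambda\to\infty$, we get $\omega=O(L\delta)$ for all $\lambda>\rho$. In particular $g^*=g(\rho)$ is bounded and solves \eqref{cavity} at $\lambda=\rho$.

\emph{Step 3: criticality.} Put $\cT f=\cS(g^{*2}f)$. By \eqref{sub} and continuity, $\cT$ has spectral radius at most $1$. Suppose it is less than $1$. The implicit function theorem then gives a positive solution $g$ of $1/g=\lambda-\cS g$, close to $g^*$, for some $\lambda<\rho$. It satisfies
$$\lambda-\sum_yw_{xy}^2g_{xy}=1/g_{zx}-w_{xz}^2g_{xz}>0\qquad(z\ne x).$$
Root $\mathbb T$, and sum the inequality $2w_{xy}|f_xf_y|\le w_{xy}^2g_{xy}f_x^2+f_y^2/g_{xy}$ over all edges from a parent $x$ to a child $y$. This gives $\|A\|\le\lambda<\rho$, a contradiction. So the spectral radius is $1$.

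The spectral radius lies between the extreme row sums of $\cT$. Hence $g^*=1+O(L\delta)$, and then $\rho=2+o(1)$ and $G_x(\rho)=1+o(1)$. As $L^2\delta\to0$, \eqref{mix} yields $\cT^L(e,f)=(1+o(1))\pi(f)$. Consequently $\cT$ has a right Perron eigenvector equal to $1+o(1)$, and an invariant probability measure $\nu=(1+o(1))\pi$. It follows that, uniformly in $j$,
$$\cT^j1=1+o(1)\quad(j\ge0),\qquad\cT^j(e,f)=(1+o(1))\pi(f)\quad(j\ge L).$$
By \eqref{green}, the mass of an NB walk is $(1+o(1))\prod w^2g^{*2}$. This proves the mixing statements in (A2). The rest of (A2) is immediate from \eqref{good}.

\emph{Step 4: the square root.} Let $u=1/g(\rho+\kappa)-1/g^*\ge0$ and $q=g^*u^2/(1+g^*u)$. Equation \eqref{cavity} becomes
$$u=\kappa+\cT u-\cT q.$$
Integrating against $\nu$ gives $\kappa=\nu(q)\le2\|u\|_\infty^2$. Iterating $L$ times then gives
$$u=(1+o(1))\pi(u)+O(L\|u\|_\infty^2).$$
So, as long as $\|u\|_\infty\le L^{-2}$, we have $u=(1+o(1))\|u\|_\infty$, and $\kappa=\nu(q)$ forces $u=(1+o(1))\sqrt\kappa$. By continuity from $\kappa=0$, this holds for all $\kappa\le n^{-1/15}$. Now $g=g^*/(1+g^*u)$, and \eqref{cavity} gives $1/G_x(\rho+\kappa)-1/G_x(\rho)=(1+o(1))\sqrt\kappa$. This proves (A1).

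\emph{Step 5: changing one weight.} Let $\tilde\rho,\tilde g^*,\tilde\cS$ belong to $\tilde w$, and put $u=1/\tilde g^*-1/g^*$. Since $g^*-\tilde g^*\le g^{*2}u$, we have
$$u\le\tilde\rho-\rho-(\tilde\cS-\cS)\tilde g^*+\cT u .$$
Integrating against $\nu=(1+o(1))\pi$ gives
$$\tilde\rho-\rho\ge\nu\big((\tilde\cS-\cS)\tilde g^*\big)=(2+o(1))(\tilde w_{xy}^2-w_{xy}^2)/n.$$
Exchanging $w$ and $\tilde w$ proves \eqref{deriv}.
\end{proof}

\subsection{Absence of traps}

The next lemma peels a sparse graph along long paths. This device is known in graph theory as path degeneracy, see \cite{NO}.

\begin{lemma}\label{traps}
Suppose $\beta\le2^{-1/2}$ and the first assertion of \textup{(A2)} holds. Let $h\ge1$ be an integer with $\beta^h\le3(\log n)^{-3}$. Suppose every subgraph of $H$ with $v\ge1$ vertices has fewer than $(1+\frac1{12h})v$ edges. Then $\|R_H\|\le\Lambda$ for large $n$.
\end{lemma}

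\begin{proof}
Delete the edges of $H$ by the following rules. At each stage use the first rule that applies, and ignore isolated vertices.
\begin{enumerate}
\item[(a)] If a vertex has degree one, orient its edge away from it and delete the edge.
\item[(b)] If a component is a cycle, orient it cyclically and delete it.
\item[(c)] Otherwise the graph is a subdivision of a multigraph of minimum degree at least three, with $K'$ edges, say. It has at least $K'/3$ more edges than vertices. By hypothesis, one of the $K'$ subdivided edges therefore has length greater than $4h$. On this path choose an edge with at least $2h$ edges on each side, delete it, and put it in a set $F$. The rest of the path is then deleted by (a).
\end{enumerate}
At the end every edge outside $F$ is oriented, and each vertex has at most one outgoing edge.

We claim that an NB walk in $H$ takes at least $2h$ steps between consecutive uses of edges of $F$. Consider such a piece of the walk, together with its two end edges in $F$. The first of its edges to be deleted cannot be deleted by (a), because each inner vertex of the piece meets two distinct edges of the piece. It cannot be deleted by (b), because the whole piece, including its end edges, would lie in that cycle. So it is an end edge, deleted by (c) while the whole piece is present. Starting from that edge, the piece must follow the chosen path for $2h$ steps. This proves the claim. In particular $F$ is a matching, so the matrix $\hw_F$ of its weights has norm at most $\beta$.

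Let $U(x,y)=\hw_{xy}$ if there is an oriented edge $x\to y$, and $U(x,y)=0$ otherwise. Each row of $U^a$ has at most one nonzero entry, so $\|U^a\|$ is the largest norm of a column. Hence $\|U^a\|^2\le\min(C,n\beta^{2a})$, and
$$\sum_{a\ge0}\|U^a\|\le C\log n.$$
An NB walk in $H\setminus F$ first follows the orientation and then goes against it. Thus $R_{H\setminus F}\le Q:=\sum_{a,b\ge0}U^a(U^T)^b$ entrywise, and $\|Q\|\le C\log^2n$.

Let $J$ be the coordinate projection onto the endpoints of $F$. By the claim, two distinct endpoints cannot reach the same vertex in $h-1$ oriented steps. So $\|JU^{h-1}\|\le\beta^{h-1}$. If $Q'$ is the part of $Q$ with $a+b\ge2h$, it follows that $\|JQ'J\|\le C\beta^{h-1}\log^2n$. Splitting each walk at the edges of $F$ gives, entrywise,
$$R_H\le Q+Q\,\hw_F\sum_{j\ge0}(JQ'J\,\hw_F)^j\,Q .$$
The ratio of the series has norm at most $C\beta^h\log^2n=o(1)$. Hence $\|R_H\|\le C\log^4n$.
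\end{proof}

The sparsity hypothesis is checked by a first moment bound. Let $\eta=1/(12h)$. Suppose that in a random graph any given $t\le2n^{0.7}$ edges are all present with probability at most $C(q/n)^t$, where $1\le q\le n^{1/50}$. Then the expected number of subgraphs with $v\le n^{0.7}$ vertices and $t=\lceil(1+\eta)v\rceil$ edges is at most
\begin{equation}\label{sparse}
C\sum_{1\le v\le n^{0.7}}\Big(\frac{en}v\Big)^v\Big(\frac{evq}n\Big)^{t}\le C\sum_{v\ge1}\big(e^3q^{1+\eta}n^{-0.3\eta}\big)^v .
\end{equation}

Now let $Q_n=\sqrt{p_n}(\log n)^{-3}$ and $v_n=\E[a^2;|a|\le Q_n]$. By \eqref{tail}, $v_n\to1$. Let $X$ be the sparse Wigner matrix built from $a1_{|a|\le Q_n}/\sqrt{v_n}$. Again by \eqref{tail},
\begin{equation}\label{trunc}
\Xi_n=\sqrt{v_n}\,X
\end{equation}
on an event of probability $1-o(1)$ that depends only on absolute values.

\begin{lemma}\label{check}
The weights of this matrix $X$ are admissible with $\vartheta=1$ and $n'=n$. So are the constant weights $w_{xy}=n^{-1/2}$.
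\end{lemma}

\begin{proof}
In both cases the weights are independent, $\E w_{xy}^2=1/n$, and $w_{xy}\le2(\log n)^{-3}$. The scalar and matrix Bernstein inequalities \cite{Tro} show that \eqref{good} holds with probability at least $1-n^{-10}$ if $C_1$ is large. Lemma \ref{edge} gives (A1) and (A2). It also gives $\hw^2\le(1+O(L\delta))w^2$. Since $t\le sL$ and $L^2\delta\to0$, (A4) follows from independence.

For the sparse weights we may discard the edges of weight zero from $H$. Take $h=1$ and $q=p_n$. Then \eqref{sparse} is $O(n^{-1/300})$, and Lemma \ref{traps} gives (A3). For the constant weights, the matrix of weights of $H$ has Hilbert--Schmidt norm $O(n^{-0.15})$, so $\|R_H\|\le2$.
\end{proof}

\subsection{Expansion of traces}\label{secexp}

From now on the weights are admissible. Put $N=n_*^{2/3}$. Closed NB walks have a marked starting point, the \emph{root}, and no NB condition links their last and first steps. For such a walk $\gamma$ with root $x$, let $\varepsilon(\gamma)$ be the product of its signs, and put $q_m(\gamma)=\rho^{-m}A^m(x,\gamma)\ge0$. This vanishes unless $m\ge|\gamma|$ and $m\equiv|\gamma|\pmod2$.

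Lift each closed walk to $\mathbb T$. Its sign is that of its NB reduction, so
\begin{equation}\label{trace}
\rho^{-m}\operatorname{Tr}X^m=\tau_m+Y_m,\qquad\tau_m=\rho^{-m}\sum_xA^m(x,x),\qquad Y_m=\sum_{|\gamma|>0}\varepsilon(\gamma)q_m(\gamma).
\end{equation}
By \eqref{green}, for $\lambda>\rho$,
\begin{equation}\label{gf}
\sum_m(\rho/\lambda)^mq_m(\gamma)=\lambda G_x(\lambda)\prod_{\text{steps }e\text{ of }\gamma}\hw_e(\lambda).
\end{equation}

Fix $r\ge1$. A tuple $\bg=(\gamma_1,\dots,\gamma_r)$ of nontrivial closed NB walks is \emph{even} if each edge $e$ is used an even number $n_e$ of times in total. Associate with it the positive measure on $[0,\infty)^r$
$$\mu_{\bg}=(2N)^{-r}\sum_{\mathbf m\in\mathbb N^r}\prod_jq_{m_j}(\gamma_j)\;\delta_{\mathbf m/2N}.$$
For $\sigma\in\{\pm1\}^r$, averaging over the signs gives
\begin{equation}\label{Pi}
\Pi_n^\sigma:=(2N)^{-r}\sum_{\mathbf m}\E\Big[\prod_j\sigma_j^{m_j}Y_{m_j}\,\Big|\,w\Big]\delta_{\mathbf m/2N}=\sum_{\bg\text{ even}}\ \prod_j\sigma_j^{|\gamma_j|}\,\mu_{\bg}.
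\end{equation}

Let $H$ be the graph of the edges used by an even tuple. Its \emph{nodes} are the roots and the vertices of degree at least three. All other vertices have degree two, so $H$ splits into \emph{chains}, which are paths or cycles joining nodes. Each $\gamma_j$ is a concatenation of complete traversals of chains.

A chain is \emph{short} if its length is at most $L$, and \emph{long} otherwise. Let $V$, $K$ and $s$ be the numbers of nodes, chains and short chains. For a node $x$ of degree $\Delta_x$, put
$$\Delta_x^*=\Delta_x+2\,\#\{j:\gamma_j\text{ has root }x\}\ge3,\qquad D=\sum_{\text{nodes }x}(\Delta_x^*-3)=2K+2r-3V.$$
The tuple is \emph{generic} if $D=s=0$ and each edge of $H$ is used exactly twice. Below, constants may depend on $r$ and on a fixed number $T$.

\begin{lemma}\label{traverse}
Fix $H$ as in \textup{(A3)}, and fix the roots. On $\Omega_n$, the even tuples with this graph and these roots satisfy
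$$\sum_{\bg}\prod_{e\in H}\hw_e^{\,n_e-2}\le C^K\Lambda^{6s+4D}\prod_{\mathrm{nodes}\ x}\Delta_x^{\Delta_x}.$$
If $D=s=0$, the tuples that are not generic contribute at most $C^Kn^{-2}$.
\end{lemma}

\begin{proof}
Let $R$ be the restriction of $R_H$ to the nodes. Call a node \emph{plain} if it has degree at most three and meets only long chains. A nontrivial NB walk from a plain node to a node begins with a long chain. So the entries of $R-I$ in plain rows and columns are at most $3\beta^L\Lambda\le3\Lambda n^{-2}$. Let $\Theta$ be the diagonal matrix equal to $1$ at plain nodes and to $\Lambda^{-1/2}$ at the others. Then $\|\Theta R\Theta\|\le5$.

Let $P(x,y)$ be the number of oriented chains from $x$ to $y$, divided by $\sqrt{\Delta_x\Delta_y}$. This is a normalized adjacency matrix, so $\|P\|\le1$.

In each tuple, mark the first two traversals of each chain. The product of $\hw$ over the unmarked steps is $\prod\hw_e^{\,n_e-2}$, and the unmarked steps form NB walks between nodes. Give each marked traversal from $x$ to $y$ the extra weight $\Theta_x\Theta_y/\sqrt{\Delta_x\Delta_y}$. The product of these extra weights is $\prod_x(\Theta_x^2/\Delta_x)^{\Delta_x}$ for every tuple. With $x_1,\dots,x_r$ the roots, we get
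\begin{align*}
\prod_x\Big(\frac{\Theta_x^2}{\Delta_x}\Big)^{\Delta_x}\sum_{\bg}\prod_e\hw_e^{\,n_e-2}
&\le\sum_{k_1+\dots+k_r=2K}\ \prod_j\big(R(\Theta P\Theta R)^{k_j}\big)(x_j,x_j)\\
&\le C^K\prod_j\Theta_{x_j}^{-2}.
\end{align*}
At most $2s+D$ nodes are not plain, and their values of $\Delta^*$ add up to at most $6s+4D$. This proves the first bound.

If $D=s=0$, there are at most $(j+1)^r3^j$ tuples with $j$ chain traversals in total. Each contributes at most $n^{-2(j-2K)}$. Summing over $j>2K$ proves the second bound.
\end{proof}

\begin{lemma}\label{uniform}
For each $K$,
$$\E\Big[1_{\Omega_n}\sum_{\bg\ \mathrm{with}\ K\ \mathrm{chains}}\mu_{\bg}([0,T]^r)\Big]\le C^KK^{-K/10}.$$
If generic tuples are omitted, the bound improves by a factor $n^{-1/10}$.
\end{lemma}

\begin{proof}
Only tuples of total length at most $2rTN$ contribute. So $K\le Cn^{2/3}$, and (A3) applies to $H$. Use \eqref{gf} with $\lambda=\rho+\kappa$, where $\kappa=\min(K/N,n^{-1/15})$. Then $(\lambda/\rho)^{2rTN}\le C^K$. If the chains have lengths $\ell_c$, (A1) gives
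$$\mu_{\bg}([0,T]^r)\le C^Kn^{-2r/3}\prod_ce^{-\sqrt\kappa\,\ell_c}\prod_{e\in H}\hw_e^{\,n_e}.$$
We sum over tuples with given $H$ and roots by Lemma \ref{traverse}. It remains to sum over $H$ and the roots, which we do for fixed $V$.

Number the nodes, and number and orient the chains. This represents each $H$ in $2^KK!\,V!$ ways. A representation consists of a map from the $2K$ chain ends to the nodes, a choice of roots, the lengths $\ell_c$, and an injective map of the subdivided graph into $K_n$. There are $(2K)!/\prod\Delta_x!$ maps of chain ends with given degrees, and at most $4^K$ degree sequences. Including the factor $\prod\Delta_x^{\Delta_x}\le e^{2K}\prod\Delta_x!$ from Lemma \ref{traverse}, the total combinatorial factor is at most
$$C^K\frac{(2K)!}{K!\,V!}\le C^KK^{K-V}\le C^KK^{(K+D)/3}.$$

By (A2), each long chain with given endpoints has total mass at most $C/n$. Apply (A4) to the graph formed by all nodes and all short chains, which has $V-s$ more vertices than edges. The expected mass of the injective maps is therefore at most $C^Kn^{V-K}$.

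Next we sum over lengths. A long chain gives at most $\kappa^{-1/2}$. A short chain, together with its factor from Lemma \ref{traverse}, gives at most $L\Lambda^6\le n^{1/30}$. As $K\le Cn^{2/3}$, each chain gives at most
$$\sqrt{N/K}+2n^{1/30}\le Cn^{1/3}K^{-9/20}.$$
Since $V-2K/3-2r/3=-D/3$, the total is at most
$$C^KK^{K/3-9K/20}\big(\Lambda^{12}K/n\big)^{D/3}\le C^KK^{-K/10}n^{-D/10}.$$
Summing over $D\ge0$ proves the first assertion.

The terms with $D\ge1$ have the stated extra factor. Requiring a short chain gains a factor $CK^2n^{-3/10}$. The remaining tuples that are not generic gain a factor $n^{-2}$ by Lemma \ref{traverse}.
\end{proof}

\subsection{Generic tuples}

Contract each chain of a generic tuple to a single edge. The result is a multigraph with $r$ roots of degree one and all other vertices of degree three, together with $r$ closed NB walks that use each edge twice. Its isomorphism class is the \emph{diagram} $\cD$ of the tuple. There are finitely many diagrams with $K$ edges. For an edge $c$ of $\cD$, let $i(c)$ and $j(c)$ be the indices, possibly equal, of the walks that use it.

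\begin{lemma}\label{generic}
Fix a diagram $\cD$ with $K$ edges, and prescribe the parities of the $K$ lengths. The sum of $\mu_{\bg}$ over the corresponding generic tuples converges vaguely, in probability, to $2^{-K}\mu_\cD$. Here $\mu_\cD$ is the measure on $[0,\infty)^r$ with Laplace transform
$$\int e^{-z\cdot t}\mu_\cD(dt)=\prod_c\frac1{\sqrt{z_{i(c)}}+\sqrt{z_{j(c)}}},\qquad z\in(0,\infty)^r.$$
\end{lemma}

\begin{proof}
Label and orient the edges of $\cD$ by their first appearance in the walks. Let $\Gamma$ be the subdivision of $\cD$ with lengths $\ell_c>L$. Generic tuples with these data correspond bijectively to injective maps $\Gamma\to K_n$.

Call a homomorphism $\Gamma\to K_n$ an \emph{immersion} if it is injective on the neighbors of each vertex. Choose first the images of the nodes and of their neighbors. By (A2), the immersions have total mass
\begin{equation}\label{imm}
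(1+o(1))\,(\vartheta n')^{V-r}(n')^{r}(n')^{-K}=(1+o(1))\,\vartheta^rN^{r-K/2},
\end{equation}
where we used $3V=2K+2r$.

Suppose all $\ell_c>4L$. We claim that on $\Omega_n$ the immersions that are not injective have expected mass at most
\begin{equation}\label{noninj}
C\Big(\sum_c\ell_c\Big)^2n^{V-K-1}.
\end{equation}
For such an immersion, choose distinct vertices $a,b\in\Gamma$ with the same image, at the smallest possible distance. We bound the mass for each fixed pair $a,b$.

Remove from each chain a segment of $L+1$ edges whose interior avoids $a$ and $b$. Each segment contributes at most $C/n$. What remains is $V$ trees, each a union of at most three paths from a node. By (A2), a tree made of boundedly many NB paths has total mass at most $Cn$.

If $a$ and $b$ lie in different trees, gluing them leaves $V-1$ such trees. If they lie in the same tree, the path between them is mapped to a closed NB walk, of length $j$ say. For $j>L$, these walks have total mass at most $C$ by (A2). For $j\le L$, the path is a geodesic, so by minimality its image is a simple cycle. The expected mass is then at most $C$ by (A4). The rest of that tree contributes a bounded factor. In every case we get $Cn^{V-1-K}$, which proves \eqref{noninj}.

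Now use \eqref{gf} with $\lambda_j=\rho e^{z_j/2N}$. By (A1), the Laplace transform of $\mu_{\bg}$ is the mass of the map $\Gamma\to K_n$ multiplied by
$$(1+o(1))(\vartheta N)^{-r}\prod_c\exp\Big(-(1+o(1))\,\ell_c\,\frac{\sqrt{z_{i(c)}}+\sqrt{z_{j(c)}}}{\sqrt N}\Big).$$
Sum over the lengths. By \eqref{imm}, the immersions give a Riemann sum which converges to $2^{-K}$ times the stated product. The terms with some $\ell_c\le4L$ contribute $O(L/\sqrt N)$. By \eqref{noninj}, removing the other immersions that are not injective changes the sum by $O(N/n)$ in expectation. The continuity theorem for Laplace transforms concludes the proof.
\end{proof}

For a generic tuple, $\prod_j\sigma_j^{|\gamma_j|}=\prod_c(\sigma_{i(c)}\sigma_{j(c)})^{\ell_c}$. Averaging this over parities, and using Lemmas \ref{uniform} and \ref{generic}, we obtain the vague convergence in probability
\begin{equation}\label{limit}
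\Pi_n^\sigma\longrightarrow\Pi^\sigma:=\sum_{\cD:\ \sigma_{i(c)}=\sigma_{j(c)}\ \text{for all }c}\mu_\cD .
\end{equation}
The limit is locally finite, and it is the same for all admissible weights.

Any two passages through a vertex of degree three share an edge. So a diagram in \eqref{limit} is a disjoint union of a diagram for the indices with $\sigma_j=1$ and a diagram for those with $\sigma_j=-1$. Thus $\Pi^\sigma$ is the product of the two measures $\Pi^{(1,\dots,1)}$ for these two sets of indices.

\subsection{Finishing the proof}\label{secend}

\begin{proof}[Proof of Proposition \ref{criterion}]
Every subsequence has a further subsequence along which, almost surely, $\Omega_n$ eventually holds and \eqref{limit} holds for all $r$ and $\sigma$. We may therefore treat the weights as deterministic.

We begin with $\tau_m$. Add up the spectral measures of $A$ at one lift of each $x$. The result is a symmetric measure. Let $\mathfrak m_n$ be its image under $\lambda\mapsto y=N(\rho-\lambda)$. The last formula of (A1), with $\kappa=z/N$, says that
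$$\int\frac{z}{y(y+z)}\,\mathfrak m_n(dy)\to\sqrt z\qquad(z>0).$$
By the continuity theorem for Stieltjes transforms, $\mathfrak m_n\to\pi^{-1}\sqrt y\,dy$ vaguely. The same formula bounds the tails. Hence, locally uniformly in $t=m/2N>0$,
$$\tau_m=(1+(-1)^m)\,\tau(t)+o(1),\qquad\tau(t)=\int_0^\infty e^{-ty}\frac{\sqrt y}\pi\,dy .$$

Let $\mathcal P_n^\pm$ be the point process of the numbers $\xi=2N\log(\pm\lambda_i(X)/\rho)$, taken over the eigenvalues with $\pm\lambda_i(X)>0$. Put $Z_n^\pm(t)=\sum_{\xi\in\mathcal P_n^\pm}e^{t\xi}$. By \eqref{trace},
\begin{equation}\label{Z}
Z_n^+(t)+(-1)^mZ_n^-(t)=\tau_m+Y_m,\qquad t=m/2N .
\end{equation}
For $t'\le t\le t''$ we have $e^{t\xi}\le e^{t'\xi}+e^{t''\xi}$. So $Z_n^+(t)+Z_n^-(t)$ is at most a constant times the average of $\tau_m+Y_m$ over the even $m$ with $t/2\le m/2N\le2t$. The mixed moments of the $Y_m$ are nonnegative. By \eqref{limit}, every moment of $Z_n^\pm(t)$ is therefore bounded, locally uniformly in $t>0$.

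It follows that $(\mathcal P_n^+,\mathcal P_n^-)$ is tight and that no points escape to $+\infty$. Let $(\mathcal P^+,\mathcal P^-)$ be a subsequential limit, and define $Z^\pm$ from it in the same way. The points with $|\xi|>B$ contribute at most $e^{-Bt/2}(Z_n^\pm(t/2)+Z_n^\pm(2t))$ to $Z_n^\pm(t)$. So $Z_n^\pm\to Z^\pm$ jointly in law, locally uniformly in $t>0$, with convergence of all moments.

Multiply \eqref{Z} by $\sigma_j^m$ and sum against a continuous function of $m/2N$ with compact support in $(0,\infty)$. The terms with alternating sign vanish in the limit. Comparing with \eqref{Pi} and \eqref{limit} gives, on $(0,\infty)^r$,
$$\E\prod_{j=1}^r\big(Z^{\sigma_j}(t_j)-\tau(t_j)\big)\,dt_1\cdots dt_r=\Pi^\sigma(dt).$$
Thus the mixed moments of $Z^+$ and $Z^-$ are the same for all admissible weights. They factor between $Z^+$ and $Z^-$, and $Z^-$ has the same moments as $Z^+$. These moments are the Laplace transforms of the moment measures of $(\mathcal P^+,\mathcal P^-)$, so they determine those measures.

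By Lemma \ref{check}, the constant weights $n^{-1/2}$ are admissible. For them $X$ is a Wigner matrix with entries $\pm n^{-1/2}$ off the diagonal, and $\rho=2\sqrt{1-2/n}$. Soshnikov's theorem \cite{Sos} states that the top eigenvalues of a real Wigner matrix with symmetric sub-Gaussian entries have the GOE limit. So in this case $\mathcal P^+$ is the GOE Airy process.

Hence, for all admissible weights, $(\mathcal P^+,\mathcal P^-)$ has the moment measures of two independent GOE Airy processes. The correlation functions of the Airy process are Pfaffians of a locally bounded kernel \cite{AGZ}. By Hadamard's inequality, its counts in bounded intervals have all exponential moments. The moment measures therefore determine the law of the pair. Finally, $2N\log(\lambda/\rho)=(1+o(1))N(\lambda-\rho)$ near the edge, because $\rho\to2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from \eqref{trunc}, Lemma \ref{check} and Proposition \ref{criterion}, since $v_n\to1$. Part (2) follows from part (1) and the continuity of $F_1$.

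For part (3), condition \eqref{tail} gives $\Pp(|a|>n^{1/100})\le1/n$ for large $n$. So $\E a^4<\infty$, and the weights of $X$ satisfy
$$\operatorname{Var}(w_{12}^2)=(1+o(1))\frac{\E a^4}{np_n}.$$
Put $W=\frac2n\sum_{x<y}w_{xy}^2$. Its summands are bounded and $n/p_n\to\infty$. By Lindeberg's theorem, $\sqrt{np_n}\,(W-\E W)$ converges in law to $\mathcal N(0,2\E a^4)$.

Resample one weight. If both configurations satisfy \eqref{good}, then \eqref{deriv} shows that $\rho-W$ changes by $o(1/n)$ times the change of the squared weight. This fails with probability at most $2n^{-10}$, and the change is always $O(n)$. The Efron--Stein inequality gives
$$\operatorname{Var}(\rho-W)\le o(1)\operatorname{Var}(w_{12}^2)+O(n^{-6})=o\big(1/(np_n)\big).$$
So $\rho(X)$ has the same Gaussian fluctuations as $W$. By part (1), $\lambda_1-\rho_n$ is of order $n^{-2/3}=o((np_n)^{-1/2})$ in probability. Taking $m_n=\sqrt{v_n}\,\E\rho(X)$ completes the proof.
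\end{proof}

\section{Proof for weighted regular graphs}\label{sec3}

\begin{proof}[Proof of Theorem \ref{regular}]
Put $w_{xy}=(d-1)^{-1/2}$ on the edges of $G_n$, and $w_{xy}=0$ elsewhere. By Proposition \ref{criterion}, it suffices to show that these weights are admissible with
$$\vartheta=\frac{d-2}{d-1},\qquad n'=\frac{nd}{d-1}.$$

\emph{Square root edge.} We have $\rho=2$. On the edges of $G_n$, \eqref{cavity} gives $g=\frac12(\lambda-\sqrt{\lambda^2-4})$ and $G_x=(\lambda-\frac d{d-1}g)^{-1}$. Thus $\hw=w$, $g(2+\kappa)=1-\sqrt\kappa+O(\kappa)$ and $G_x(2)=1/\vartheta$. This proves (A1).

\emph{Mixing.} By Friedman's theorem \cite{Fri}, with probability tending to one all nontrivial eigenvalues $\lambda$ of $G_n$ satisfy $|\lambda|\le2\sqrt{d-1}+0.1<d$. Let $B$ be the NB matrix on directed edges. By \cite[Proposition 3.1]{LP}, $B$ is unitarily similar to a block diagonal matrix. Its blocks are the eigenvalue $d-1$ of the constant vector, eigenvalues $\pm1$, and triangular $2\times2$ blocks with bounded entries, whose diagonal entries are the roots of $\theta^2-\lambda\theta+d-1=0$. Hence, for some $c<1$,
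$$\big\|(d-1)^{-j}B^j-(nd)^{-1}\mathbf 1\mathbf 1^T\big\|\le Cjc^j .$$
For $C_0$ large this is the mixing statement in (A2). The other statements in (A2) follow by direct counting.

\emph{Subgraph counts.} The configuration model is simple with probability bounded below \cite{Bol}. So a given simple graph with $t\le2n^{0.7}$ edges and degrees $k_x$ is contained in $G_n$ with probability at most
\begin{equation}\label{conf}
C\,(nd-2t)^{-t}\prod_xd(d-1)\cdots(d-k_x+1).
\end{equation}
In (A4) at most $t+s$ vertices are not isolated. The product in \eqref{conf} is then at most $(\frac d{d-1})^{t+s}(d-1)^{2t}$. Multiplying by $n^v(d-1)^{-t}$ gives
$$\E M_\Gamma\le Cn^{v-t}\Big(\frac d{d-1}\Big)^se^{Ct^2/n}.$$
Since $t^2/n\le sLn^{-0.3}$, this proves (A4).

\emph{No traps.} We have $\beta\le2^{-1/2}$, so $h=\lceil9\log\log n\rceil$ satisfies $\beta^h\le(\log n)^{-3}$. By \eqref{conf}, the estimate \eqref{sparse} applies with $q=2d$. Its right side tends to zero, because $n^{-0.3/(12h)}\to0$. Lemma \ref{traps} now gives (A3).

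Proposition \ref{criterion} yields the convergence in law. The last assertion of the theorem follows from the continuity of $F_1$.
\end{proof}

\end{document}
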